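\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\P}{\mathrm{P}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Failure of Nakao's theorem for the stochastic heat equation,\\
and the sharp Sobolev exponent for pathwise uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For one-dimensional It\^o equations whose diffusion coefficient is bounded below, Nakao's theorem gives pathwise uniqueness whenever the coefficient has bounded variation. For the stochastic heat equation with space-time white noise, the known criterion is H\"older continuity of order $3/4$, which makes no use of ellipticity. We show that Nakao's theorem is false for this equation, and we find the Sobolev condition that replaces it. For every $p<3/2$, there is a nondecreasing coefficient $\sigma:\R\to[1,2]$, with $\sigma'\in L^p$ and locally Lipschitz away from one point, for which pathwise uniqueness fails and no strong solution exists. If $\sigma'\in L^{3/2}$, then pathwise uniqueness holds. Both proofs depend on how often the solution visits a given level. We estimate this by replacing the solution, on a small rectangle, with a Gaussian field.
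\end{abstract}

\section{Introduction}

A stochastic equation has the property of {\em pathwise uniqueness} if any two solutions with the same initial value and the same noise coincide. A solution is {\em strong} if it is adapted to the filtration of the noise. A basic problem is to decide how rough the diffusion coefficient may be before these properties are lost.

For the equation $\d X_t=\sigma(X_t)\,\d B_t$ on $\R$, H\"older continuity of order $1/2$ suffices \cite{YW}. Barlow \cite{Barlow} showed that this order cannot be lowered, even if $\sigma$ is bounded below. Ellipticity nevertheless makes a great difference when regularity is measured in an integral sense, as Nakao \cite{Nakao} discovered.

\begin{theorem}\label{t:nakao}
If $\sigma$ is bounded, $\inf\sigma>0$ and $\sigma$ has locally bounded variation, then pathwise uniqueness holds for $\d X_t=\sigma(X_t)\,\d B_t$.
\end{theorem}

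Le Gall \cite{LeGall} extended this to coefficients of finite quadratic variation. In particular, every bounded monotone coefficient with positive infimum is covered.

We now turn to the stochastic heat equation
\begin{equation}\label{SHE}
\frac{\partial}{\partial t}u(t,x)=\frac12\frac{\partial^2}{\partial x^2}u(t,x)+\sigma(u(t,x))\,\dot W(t,x),\qquad u(0,\cdot)=u_0,
\end{equation}
where $\dot W$ is space-time white noise in one spatial dimension. The following result is due to Mytnik and Perkins \cite{MP} for $\gamma>3/4$, and to Li, Xiong and Yang \cite{LXY} for $\gamma=3/4$.

\begin{theorem}\label{t:mp}
If $\sigma$ is H\"older continuous of order $\gamma\ge3/4$, then pathwise uniqueness holds for \eqref{SHE} on the line.
\end{theorem}

Mueller, Mytnik and Perkins \cite{MMP} proved that uniqueness fails for $\sigma(z)=|z|^\gamma$, $\gamma<3/4$. Very recently, pathwise uniqueness was also disproved for nonnegative solutions with $\sigma(z)=\sqrt z$ \cite{SBM}. In these examples, $\sigma$ vanishes. For elliptic coefficients, Han \cite[Theorem 1.1]{Han2}, improving on \cite{Han1}, obtained the following result on the circle $\T=\R/\mathbb Z$. (His equation has $\partial_x^2$ in place of $\frac12\partial_x^2$, which is a linear change of time.)

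\begin{theorem}\label{t:han}
If $\sigma$ is bounded, $\inf\sigma>0$ and $\sigma$ is H\"older continuous of some positive order, then for every $u_0\in L^2(\T)$ and $T>0$, equation \eqref{SHE} has a weak solution on $[0,T]\times\T$, and its law is unique.
\end{theorem}

Strong solvability is left aside in \cite{Han2}. Does Theorem \ref{t:nakao} extend to \eqref{SHE}? If not, what integrability of $\sigma'$ is needed? By the Sobolev embedding, the hypothesis of Theorem \ref{t:mp} follows from $\sigma'\in L^4$, while Theorem \ref{t:nakao} would suggest $\sigma'\in L^1$. We know of no published result between these two exponents.

The main objective of this paper is to answer both questions: {\em Nakao's theorem fails for \eqref{SHE}, and the critical exponent is $3/2$.}

Our starting point is an idea that Dalang, Nualart and Pu \cite{DNP} used for a different purpose, namely to bound hitting probabilities by Hausdorff measure. On a rectangle $Q$ with sides $r^2$ and $r$, they replace the oscillation of $u$ by that of a Gaussian field, and then control this Gaussian oscillation jointly with the value of $u$. For $\sigma$ with three bounded derivatives, this gives
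\begin{equation}\label{dnp}
\P\Big\{\inf_Q|u-z|\le r^{1/2}\Big\}\le Cr^{1/2},
\end{equation}
with no loss in the exponent. (Local Gaussian approximations of $u$ go back to \cite{KSXZ,FKM}.) Our coefficients are too rough for the Malliavin calculus of \cite{DNP}, but we show that the idea survives. We obtain \eqref{dnp}, together with upper and lower density bounds, for every elliptic H\"older coefficient.

The link with uniqueness is as follows. By \eqref{dnp}, about $r^{-5/2}$ rectangles of size $r$ meet a given level of $u$. Suppose that near this level, $\sigma$ has slope $r^{-1}$ on an interval of length $r^{3/2}$. Then, in each of these rectangles, the noise acts strongly on any difference of two solutions whose height is less than $r^{3/2}$, that is, whose mass is less than $r^{5/2}$. The number of rectangles times this mass is of order one, and so is the $L^{3/2}$-norm of the slope.

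We also borrow from other sources. Seeding an equation with small masses of both signs comes from \cite{BMP,MMP}. That an order-preserving conservative evolution contracts $L^1$ is the principle of Crandall and Tartar \cite{CT}, and order preservation for \eqref{SHE} is classical \cite{Shiga}. Maximal functions are a standard tool for equations with Sobolev coefficients \cite{CJ}. Freezing a coefficient at the terminal point is the parametrix device; compare \cite{BP}.

\section{Main results}

We consider \eqref{SHE} on $\T$. Let $G_t(x)$ be the heat kernel of $\frac12\partial_x^2$ on $\T$, let $G_tf=G_t*f$, and set
\[
\cS_sh(t,x)=\int_s^t\!\int_\T G_{t-a}(x-y)\,h(a,y)\,W(\d a\,\d y).
\]
A solution is a continuous adapted field $u$ such that $u(t)=G_tu_0+\cS_0(\sigma(u))(t)$, on a space with a filtration $(\F_t)$ that satisfies the usual conditions and for which $W$ is a white noise \cite{Walsh}. Our standing assumptions are that $u_0$ is deterministic and $\frac12$-H\"older continuous, and that for some $\Sigma<\infty$ and $\gamma\in(0,1]$,
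\begin{equation}\label{stand}
1\le\sigma(z)\le\Sigma,\qquad|\sigma(z)-\sigma(z')|\le\Sigma|z-z'|^\gamma .
\end{equation}
Any positive lower bound can be reduced to $1$ by rescaling $u$. Our main result is the following.

\begin{theorem}\label{main}
(a) For every $p\in[1,3/2)$, there is a nondecreasing absolutely continuous function $\sigma:\R\to[1,2]$ that satisfies \eqref{stand}, is locally Lipschitz on $\R\setminus\{0\}$, has $\sigma'\in L^p(\R)$, and has the following property. For $u_0\equiv0$ and every $T>0$, pathwise uniqueness fails for \eqref{SHE} on $[0,T]$, and there is no strong solution on $[0,T]$.

(b) If $\sigma$ satisfies \eqref{stand} and is locally absolutely continuous with $\sigma'\in L^{3/2}_{\rm loc}(\R)$, then pathwise uniqueness holds for \eqref{SHE}, and a strong solution exists.
\end{theorem}

The proof is given at the end of this section. It uses three estimates that are valid for every solution under \eqref{stand}. Fix $T>0$. Write $[f]_\alpha$ for the $\alpha$-H\"older seminorm on $\T$, and $[f]=[f]_{1/4}$. The first estimate is the Gaussian approximation.

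\begin{proposition}\label{p:lin}
Let $0\le s\le t'\le t\le T$, $t-s\le\tau\le T$ and $|x-x_0|\le\tau^{1/2}$. Set $v=\cS_s1$ and define $L$ by
\[
G_{t-t'}u(t')(x)=G_{t-s}u(s)(x)+\sigma(u(s,x_0))\,G_{t-t'}v(t')(x)+L.
\]
Then for all $q\ge2$, $\ \E[|L|^q\mid\F_s]^{1/q}\le C_q(1+[u(s)])\,\tau^{1/4+\gamma/8}$.
\end{proposition}

\noindent{\em Densities and hitting probabilities}
\medskip

Let $g(w,\cdot)$ be the centered Gaussian density with variance $w$, and let $V(\tau)=\int_0^\tau\|G_a\|_2^2\,\d a$. Then $V(\tau)\asymp\tau^{1/2}$ for $\tau\le T$.

\begin{proposition}\label{p:dens}
Fix $K_0\ge1$, $t\le T$ and $x\in\T$. Let $s$ be a stopping time and $\tau=t-s$. On the event $\{\tau>0,\ [u(s)]\le K_0\tau^{-1/16}\}$, the conditional law of $u(t,x)$ given $\F_s$ has a density $\mathsf p$ such that
\[
\big|\mathsf p(z)-g\big(\sigma(z)^2V(\tau),\,z-G_\tau u(s)(x)\big)\big|\le C\tau^{\gamma/16-1/4},\qquad z\in\R.
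\]
In particular, $\mathsf p\le C\tau^{-1/4}$. For small $\tau$, we also have $\mathsf p(z)\ge c\,\tau^{-1/4}$ when $|z-G_\tau u(s)(x)|\le2\tau^{1/4}$.
\end{proposition}

Taking $s=0$ shows that the density of $u(t,x)$ is at most $Ct^{-1/4}$.

\begin{theorem}\label{t:hit}
For small $r>0$, $r\le t_0\le T-r^2$, $z\in\R$ and $Q=[t_0,t_0+r^2]\times[x_0-r,x_0+r]$,
\[
\P\Big\{\inf_Q|u-z|\le r^{1/2}\Big\}\le C\,t_0^{-1/4}\,r^{1/2}.
\]
\end{theorem}

These three results are proved in Section \ref{s:gauss}.
\medskip

\noindent{\em A staircase coefficient}
\medskip

Fix $\eta\in(0,1/100)$. Let $r_k=\exp(-(1+\eta)^k)$, so that $r_{k+1}=r_k^{1+\eta}$, and set
\begin{equation}\label{par1}
\tau_k=r_k^{2+56\eta},\qquad\rho_k=r_k^{1/2-\eta},\qquad\delta_k=r_k^{3/2-37\eta},\qquad S_k=(\delta_k\rho_k)^{-1/2}=r_k^{-1+19\eta}.
\end{equation}
For $\lambda=1,2$, let $A_k(\lambda)$ be the set of points within distance $\lambda\delta_k$ of $\tau_k^{1/4}\mathbb Z\cap[-2\rho_k,2\rho_k]$. Its Lebesgue measure satisfies
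\begin{equation}\label{sizeA}
|A_k(\lambda)|\le C\delta_k\rho_k\tau_k^{-1/4}=Cr_k^{3/2-52\eta}.
\end{equation}
For $k_1\ge1$, define
\begin{equation}\label{stair}
\sigma(z)=1+\sum_{k\ge k_1}S_k\,\big|A_k(2)\cap(-\infty,z]\big|.
\end{equation}

\begin{theorem}\label{t:stair}
Suppose that the function \eqref{stair} satisfies \eqref{stand} with $\Sigma=2$ and $\gamma=1/4$. Let $u_0\equiv0$ and $T>0$. Then on some filtered space, there are two solutions $u,u'$ of \eqref{SHE} on $[0,T]$, driven by the same noise, such that $\P\{u\ne u'\}>0$.
\end{theorem}

This theorem is proved in Section \ref{s:non}.
\medskip

\noindent{\em Proving Theorem \ref{main}}
\medskip

\noindent(a) The derivative of \eqref{stair} has compact support, so we may assume that $p\ge4/3$. Take $\eta=(3/2-p)/60$. By \eqref{sizeA},
\[
\|S_k\one_{A_k(2)}\|_p^p\le Cr_k^{3/2-p-52\eta}=Cr_k^{8\eta}.
\]
Hence $\sigma'\in L^p$. For $k_1$ large, $\|\sigma'\|_1\le1$ and $\|\sigma'\|_{4/3}\le1$, so that \eqref{stand} holds with $\Sigma=2$ and $\gamma=1/4$. The sets $A_k(2)$ shrink to $\{0\}$, so $\sigma$ is locally Lipschitz elsewhere. By Theorem \ref{t:stair}, pathwise uniqueness fails.

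The weak form of \eqref{SHE} expresses the martingale measure $\sigma(u)W$ in terms of $u$. Since $\sigma\ge1$, it also expresses $W$ in terms of $u$. Theorem \ref{t:han} therefore determines the joint law of $(u,W)$. If one solution had the form $\Phi(W)$, then every solution would equal $\Phi$ of its noise, and this contradicts Theorem \ref{t:stair}.

(b) Pathwise uniqueness is proved in Section \ref{s:uniq}. Strong existence then follows from weak existence and the Yamada--Watanabe theorem \cite[Theorem 3.14]{Kurtz}. \qed

\begin{remark}
Part (b) applies to the cusp $\sigma(z)=1+(|z|\wedge1)^\beta$ for every $\beta>1/3$. The example in part (a) is a staircase whose steps accumulate at $0$. We do not decide the case of the cusp with $\beta\le1/3$, nor that of a single jump.
\end{remark}

We end this section with notation and standard facts. Constants $c,C$ may depend on $\Sigma$, $\gamma$, $T$, $u_0$ and on parameters that have been fixed. A quantity is {\em negligible} if it is $O(r^q)$ for every $q$, where $r$ is the current scale. For $0<\alpha<1/2$, we have $[G_tf]_\alpha\le[f]_\alpha$ and
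\begin{equation}\label{heat}
|G_tf-f|\le C[f]_\alpha t^{\alpha/2},\quad|\partial_xG_tf|\le C[f]_\alpha t^{(\alpha-1)/2},\quad|\partial_tG_tf|\le C[f]_\alpha t^{\alpha/2-1}.
\end{equation}
Give space-time the metric $|t-t'|^{1/2}+|x-x'|$. If $h$ is predictable and bounded, then by the inequalities of Burkholder and Kolmogorov, the $\alpha$-H\"older seminorm of $\cS_sh$ on $[s,T]\times\T$ has conditional moments of all orders given $\F_s$. They are bounded in terms of $\sup|h|$. We write $\Gamma_\alpha(s,t)$ for this seminorm of $\cS_s(\sigma(u))$ on $[s,t]\times\T$. It is continuous in $t$, and
\begin{equation}\label{reg}
[u(t)]_\alpha\le[u(s)]_\alpha+\Gamma_\alpha(s,t).
\end{equation}

\section{Proving Propositions \ref{p:lin} and \ref{p:dens} and Theorem \ref{t:hit}}\label{s:gauss}

\begin{proof}[Proof of Proposition \ref{p:lin}]
We have
\[
L=\int_s^{t'}\!\!\int G_{t-a}(x-y)\,[\sigma(u(a,y))-\sigma(u(s,x_0))]\,W(\d a\,\d y).
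\]
The conditional $L^q$-norm of $u(a,y)-u(s,x_0)$ is at most $C(1+[u(s)])(\tau^{1/2}+|x-y|)^{1/4}$. By the inequalities of Burkholder and Minkowski, the square of the conditional $L^q$-norm of $L$ is at most
\[
C(1+[u(s)])^2\int_0^\tau\!\!\int G_a(y)^2(\tau^{1/2}+|y|)^{\gamma/2}\,\d y\,\d a\le C(1+[u(s)])^2\,\tau^{1/2+\gamma/4}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:dens}]
All expectations are conditional on $\F_s$, and we work on the stated event.
\smallskip

\noindent{\it Step 1:} The process $M_a=G_{t-a}u(a)(x)$, $s\le a\le t$, is a continuous martingale with $M_t=u(t,x)$. Its bracket is $\d\langle M\rangle_a=\kappa_a\|G_{t-a}\|_2^2\,\d a$, where $\kappa_a$ is the average of $\sigma(u(a,y))^2$ with weight $G_{t-a}(x-y)^2$. Since $|u(a,y)-M_a|\le C[u(a)](|x-y|+(t-a)^{1/2})^{1/4}$,
\[
|\kappa_a-\sigma(z)^2|\le C|M_a-z|^\gamma+C[u(a)]^\gamma(t-a)^{\gamma/8}.
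\]
We use $\theta=V(t-a)\asymp(t-a)^{1/2}$ as a clock. The event $\{\Gamma_{1/4}(s,t)>(t-a)^{-1/16}\}$ has probability at most $C\theta^2$. Off this event, \eqref{reg} shows that the last term above is at most $C\theta^{\gamma/8}$.
\smallskip

\noindent{\it Step 2:} Let $D(\theta)=\sup_z\E[g(\theta,M_a-z)]$, which is at most $\theta^{-1/2}$. For $w\ge\theta$, the semigroup property gives $\E[g(2w,M_a-z)]\le D(\theta)$. Also,
\[
(|y|^\gamma+\theta^{\gamma/8})\,|\partial_y^2g(w,y)|\le C\theta^{\gamma/8-1}g(2w,y),\qquad|\partial_y^2g(w,y)|\le C\theta^{-3/2}.
\]
Fix $z$ and $\ep\ge0$, and apply It\^o's formula to $g(w,M_a-z)$ with $w=\sigma(z)^2\theta+\ep$. The drift is $\frac12(\kappa_a-\sigma(z)^2)\,\partial_y^2g\;|\d\theta|$. Let $a_1$ be the time at which the clock equals $\theta_1$, where $\theta_1+\ep>0$. With $V=V(\tau)$, we obtain
\begin{equation}\label{param}
\big|\E[g(\sigma(z)^2\theta_1+\ep,M_{a_1}-z)]-g(\sigma(z)^2V+\ep,M_s-z)\big|\le C\int_{\theta_1}^V\theta^{\gamma/8-1}(D(\theta)+1)\,\d\theta .
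\end{equation}
First take $\ep=0$. Since $g(\theta_1,\cdot)\le\Sigma\,g(\sigma(z)^2\theta_1,\cdot)$, Gronwall's lemma gives $D\le CV^{-1/2}$ on $(0,V]$. The right-hand side of \eqref{param} is therefore at most $CV^{\gamma/8-1/2}$. Now take $\theta_1=0$ and let $\ep\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:hit}]
Let $\tau=r^{2-\gamma/2}\le r$ and $s=t_0-\tau$. Set $v=\cS_s1$, $\sigma_0=\sigma(u(s,x_0))$ and $m=G_\tau u(s)(x_0)$. On $Q$, write $u(t,x)=G_{t-s}u(s)(x)+\sigma_0v(t,x)+L(t,x)$.
\smallskip

\noindent{\it Step 1:} By Proposition \ref{p:lin}, $\|L(t,x)\|_{L^q(\Omega)}\le C_qr^{1/2+\gamma/16}$ on $Q$. The $\frac14$-H\"older seminorm of $L=\cS_s(\sigma(u)-\sigma_0)$ has bounded moments. A union bound over a net of mesh $r^4$ shows that $\P\{\sup_Q|L|>r^{1/2}\}$ is negligible.

By \eqref{heat} with $\alpha=1/2-\gamma/16$, we have on $Q$
\[
|G_{t-s}u(s)(x)-m|\le C[u(s)]_\alpha\,r\,\tau^{(\alpha-1)/2}\le C[u(s)]_\alpha\,r^{1/2+\gamma/16}.
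\]
This is also at most $r^{1/2}$, except with negligible probability.
\smallskip

\noindent{\it Step 2:} Let $V=V(\tau)\ge cr$ and $\chi=v(t_0,x_0)/\sqrt V$, which is a standard normal variable. By Gaussian regression,
\[
v(t,x)-v(t_0,x_0)=\varrho(t,x)\chi+v^\perp(t,x),
\]
where $v^\perp$ is independent of $\chi$ and $|\varrho|\le Cr^{1/2}$ on $Q$. The increments of $v^\perp$ have smaller variance than those of $v$. Therefore $O=r^{-1/2}\sup_Q|v^\perp|$ has bounded moments. The variables $\chi$ and $O$ and the $\sigma$-field $\F_s$ are independent.

Up to an event of negligible probability, $\inf_Q|u-z|\le r^{1/2}$ implies
\begin{equation}\label{hit1}
|m-z+\sigma_0\sqrt V\chi|\le Cr^{1/2}(1+O+|\chi|).
\end{equation}
Given $\F_s$ and $O$, the probability that \eqref{hit1} holds and $n\le|\chi|<n+1$ is at most
\[
Ce^{-n^2/2}\,(r/V)^{1/2}\,(2+O+n)\,\one\{|m-z|\le C\sqrt V(2+O+n)\}.
\]
Given $\F_s$, Chebyshev's inequality shows that $|u(t_0,x_0)-m|\le2\Sigma\sqrt V$ with probability at least $3/4$. Hence, by Proposition \ref{p:dens}, $\P\{|m-z|\le\lambda\sqrt V\}\le C\lambda\sqrt V\,t_0^{-1/4}$ for $\lambda\ge1$. The probability of \eqref{hit1} is thus at most
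\[
Ct_0^{-1/4}r^{1/2}\sum_{n\ge0}e^{-n^2/2}\,\E[(2+O+n)^2]\le Ct_0^{-1/4}r^{1/2}.\qedhere
\]
\end{proof}

\section{Proof of pathwise uniqueness in Theorem \ref{main}(b)}\label{s:uniq}

In this section and the next, we use the three lemmas of Section \ref{s:tech}.

Let $u,u'$ be two solutions with the same noise. For $K_1$ large, let $R$ be the first time at which $\|u(t)\|_\infty$, $\|u'(t)\|_\infty$ or $[u(t)]$ reaches $K_1$. It suffices to show that $u=u'$ up to time $R\wedge T$. Let $\bar\sigma(z)=\sigma((-K_1)\vee z\wedge K_1)$. The measure $\nu(\d z)=|\bar\sigma'(z)|^{3/2}\,\d z$ is finite. Set
\[
H=(\bar\sigma(u)-\bar\sigma(u'))\one_{\{t\le R\}},\qquad e=\cS_0H,
\]
so that $e=u-u'$ up to time $R$. Let $1/r$ be a large integer. With the convention $0/0=0$, write
\[
H=be+h_0,\qquad b=\frac He\,\one_{\{|H|\le|e|/r\}},\qquad h_0=H\,\one_{\{|H|>|e|/r\}}.
\]

\noindent{\it Step 1: bounds on $b$ and $h_0$.} The function $\sigma^*(z)=\sup_{z'\ne z}|\bar\sigma(z')-\bar\sigma(z)|/|z'-z|$ belongs to $L^{3/2}$, by the Hardy--Littlewood maximal theorem. We have $|b|\le\varphi(u)\one_{\{t\le R\}}$, where $\varphi=\sigma^*\wedge r^{-1}$. By dominated convergence,
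\begin{equation}\label{smallb}
r^{1/2}\|\varphi\|_2^2\le\int(\sigma^*)^{3/2}\,(1\wedge r\sigma^*)^{1/2}\,\d z\longrightarrow0\qquad(r\downarrow0).
\end{equation}

Let $\mathcal J_l=[lr^{1/2},(l+1)r^{1/2})$ and $\nu_l=\nu(\mathcal J_{l-1}\cup\mathcal J_l\cup\mathcal J_{l+1})$. Suppose that $h_0\ne0$ and $u\in\mathcal J_l$ at some point, and let $J$ be the interval between $u$ and $u'$ there. H\"older's inequality gives
\[
|J|/r<|H|\le|J|^{1/3}\nu(J)^{2/3},\qquad\text{hence}\qquad|J|<r^{3/2}\nu(J).
\]
For small $r$, it follows that $|J|\le r^{1/2}$ and $|H|\le r^{1/2}\nu_l$. It also follows that $u$ lies in the set $B_l$ where the uncentered maximal function of the restriction of $\nu$ to $\mathcal J_{l-1}\cup\mathcal J_l\cup\mathcal J_{l+1}$ exceeds $r^{-3/2}$. By the weak type inequality,
\begin{equation}\label{h0}
|h_0|\,\one_{\{u\in\mathcal J_l\}}\le r^{1/2}\nu_l\,\one_{B_l}(u),\qquad|B_l|\le Cr^{3/2}\nu_l .
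\end{equation}

\noindent{\it Step 2: one rectangle and one level.} Let $t_j=jr^2$ and $x_i=ir$. Fix $i,j,l$. Let $h$ be the product of $h_0$ and the indicator of $\{t_j<t\le t_{j+1},\ x_i\le x<x_{i+1},\ u\in\mathcal J_l\}$. Let $Y=Y_{ijl}$ solve the linear equation $Y=\cS_0(bY+h)$. By uniqueness for this equation, $e=\sum_{i,j,l}Y_{ijl}$ on $[0,T]$.

Set $\omega(x)=e^{|x-x_i|/r}$, and let $\tn f$ be the norm of $\omega f$ in $L^2(\Omega\times[t_j,t_{j+2}]\times\T)$. For $t-a\le2r^2$, the kernel $k=\omega(x)G_{t-a}(x-y)/\omega(y)$ satisfies $\int k^2\,\d x\le C(t-a)^{-1/2}$. Lemma \ref{l:trace} and \eqref{smallb} give $\tn{bY}\le\frac12\tn{bY+h}$ for small $r$. Hence $\tn{bY+h}\le2\tn h$. By the It\^o isometry, \eqref{h0} and the bound $Ct^{-1/4}$ on the density of $u(t,x)$,
\[
\tn Y^2\le Cr\,\tn h^2\le Cr\cdot r\nu_l^2\cdot r^{3/2}\nu_l\cdot r^3t_{j+1}^{-1/4}=Cr^{13/2}\nu_l^3\,t_{j+1}^{-1/4}.
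\]

The field $Y$ vanishes up to the stopping time $\inf\{t:\int_0^t\!\int h^2>0\}$. So $Y\equiv0$ unless $u$ visits $\mathcal J_l$ in $[t_j,t_{j+1}]\times[x_i,x_{i+1}]$. Call the probability of such a visit $P$. Since $\int\omega^{-2}\le r$, the Cauchy--Schwarz inequality yields
\[
\int_{t_j}^{t_{j+2}}\E\|Y(t)\|_1\,\d t\le(2r^3P)^{1/2}\,\tn Y .
\]
After $t_{j+1}$, the equation for $Y$ is homogeneous. By Lemma \ref{l:L1}, for a.e.\ $t\ge t_{j+2}$, $\E\|Y(t)\|_1$ is at most its average over $[t_{j+1},t_{j+2}]$. Therefore
\begin{equation}\label{piece}
\int_0^T\E\|Y_{ijl}(t)\|_1\,\d t\le C\,P^{1/2}\,r^{11/4}\,\nu_l^{3/2}\,t_{j+1}^{-1/8}.
\end{equation}

\noindent{\it Step 3: summation.} If $t_j\ge r$, then $P\le Cr^{1/2}t_{j+1}^{-1/4}$ by Theorem \ref{t:hit}. The sum of \eqref{piece} over these $j$ and over all $i$ is then at most $C\nu_l^{3/2}$. If $t_j<r$, we use $P\le1$, and the corresponding sum is at most $Cr^{5/8}\nu_l^{3/2}$. Thus
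\[
\int_0^T\E\|e(t)\|_1\,\d t\le C\sum_l\nu_l^{3/2}\le3C\,\nu(\R)\,\sup_l\nu_l^{1/2}.
\]
The right-hand side tends to $0$ with $r$, because $\nu$ is finite and has no atoms. So $e=0$. \qed
\medskip

Note that any loss in the exponent of Theorem \ref{t:hit} would have destroyed this last step.

\section{Proof of Theorem \ref{t:stair}}\label{s:non}

Fix a solution $u$. We perturb it by small seeds of random sign, placed near its zero set. We show that the total perturbation tends to zero while its effect does not. To measure the effect, we use an auxiliary field in which mass is removed so as to keep different seeds apart. Lemma \ref{l:L1} will show that the removed mass does little harm.

Let $\zeta=\eta^3$ and $\alpha=1/2-\zeta$. We fix a large integer $k_0\ge k_1$ and let $N>k_0$. All estimates are for $k\ge k_0$, with constants that do not depend on $k$, $k_0$ or $N$. Let $\sigma_N$ be given by \eqref{stair} with the sum restricted to $k\le N$, and set
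\[
H_N(z,y)=\sigma_N(z+y)-\sigma_N(z).
\]
This function is bounded by $1$, is Lipschitz in $y$, and has the sign of $y$. For $k_0\le k\le N$,
\begin{equation}\label{slope}
|H_N(z,y)|\ge S_k\,(|y|\wedge\delta_k)\qquad\text{if }z\in A_k(1).
\end{equation}
When $k$ is understood, we write $r=r_k$ and $r'=r_{k+1}$. We use the masses
\[
\mu_k=r_k^{5/2-\eta},\qquad m_k=r_k^{5/2-7\eta}.
\]

\subsection{A tree of boxes}

A {\em box of level $k$} is a rectangle $Q=[s_Q,t_Q]\times I_Q$, where $t_Q=s_Q+3r^2$ and $I_Q$ is an interval of length $r^{1-\zeta}$ centered at a point $x_Q$. If $k<N$, its {\em children} are boxes of level $k+1$ that form a grid with
\[
n_k=\lfloor r^{2+3\zeta}/(3r'^2)\rfloor\ \text{rows}\qquad\text{and}\qquad n_k'=\lfloor r^{1+3\zeta}/r'^{\,1-\zeta}\rfloor\ \text{columns}.
\]
They have disjoint interiors and lie in $[s_Q+r^2,s_Q+r^2+r^{2+3\zeta}]\times[x_Q,x_Q+r^{1+3\zeta}]$. The boxes in one row share the same time interval. The {\em root} is a box of level $k_0$ that starts at time $0$ and ends before $T$. The boxes of level $N$ are the {\em leaves}. Directly from the definitions,
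\begin{equation}\label{count}
n_k\le r^{-2\eta},\quad n_k'\le r^{-\eta},\quad n_kn_k'\ge c\,r^{-3\eta+8\zeta},\quad\mu_{k+1}\le r^{2\eta}\mu_k,\quad m_{k+1}\ge r^{-3\eta}\mu_k .
\end{equation}

We call a box $Q$ of level $k$ {\em open} if
\[
|G_{r^2}u(s_Q)(x_Q)|\le r^{1/2}\qquad\text{and}\qquad[u(s_Q)]_\alpha\le r^{-\zeta}.
\]
The root is open, because $u_0\equiv0$. Let $R_Q=\inf\{t\ge s_Q:\Gamma_\alpha(s_Q,t)\ge r^{-\zeta}\}$. Then $\P\{R_Q\le t_Q\mid\F_{s_Q}\}$ is negligible. If $Q$ is open, then \eqref{heat} and \eqref{reg} show that for $s_Q\le t\le R_Q\wedge t_Q$ and $x\in I_Q$,
\begin{equation}\label{good}
[u(t)]_\alpha\le2r^{-\zeta},\qquad|G_{\tau_k}u(t)(x)|\le Cr^{1/2-3\zeta}\le\rho_k .
\end{equation}

\begin{lemma}\label{l:open}
There is $c_*\in(0,1)$ such that, if $Q'$ is a child of a box $Q$ of level $k$, then on the event that $Q$ is open,
\[
\P\{Q'\text{ is open}\mid\F_{s_Q}\}\ge\pi_k:=c_*r_k^{\eta/2}.
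\]
\end{lemma}

\begin{proof}
Apply Proposition \ref{p:lin} with $s=s_Q$, $t'=s_{Q'}$, $t=t'+r'^2$, $x=x_0=x_{Q'}$ and $\tau=2r^2$. It expresses $G_{r'^2}u(s_{Q'})(x_{Q'})$ as a sum of three terms. By \eqref{heat}, the first differs from $G_{r^2}u(s_Q)(x_Q)$ by at most $Cr^{1/2+\zeta}$, so it is at most $2r^{1/2}$ in absolute value. The second is conditionally centered Gaussian, with variance of order $r$. The sum of these two terms therefore lies in $[-\frac12r'^{1/2},\frac12r'^{1/2}]$ with conditional probability at least $c(r'/r)^{1/2}=cr^{\eta/2}$.

The third term has conditional $L^q$-norm at most $C_qr^{1/2+1/16-\zeta}$. So it exceeds $\frac12r'^{1/2}$ in absolute value with negligible probability. Finally, on $\{R_Q>t_Q\}$ we have $[u(s_{Q'})]_\alpha\le2r^{-\zeta}\le r'^{-\zeta}$.
\end{proof}

\subsection{The auxiliary field}

Attach to the leaves independent symmetric signs $\epsilon_Q$. We take them independent of $(u,W)$ and add them to $\F_0$. Proceeding forward in time, we decide which boxes are {\em launched}, and we give each box an {\em input} and an {\em output} $X_Q$. The root is launched. If a box is not launched, then neither are its descendants, and its input and output are $0$. For a launched box $Q$ of level $k$, the rules are as follows.

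\begin{enumerate}
\item[(i)] If $Q$ is a leaf, its input arrives at time $s_Q$ and is the {\em seed} $\epsilon_Q\mu_N\phi_Q$. Here $\phi_Q$ is the tent function with integral $1$ supported in $[x_Q-r_N,x_Q+r_N]$.

\item[(ii)] If $Q$ is not a leaf, then at the start of each row we launch all open children in that row, provided two conditions hold. No earlier child of $Q$ has had a nonzero output, and the total mass of the seeds placed so far in $Q$ is at most $\mu_k/2$. If at the end of a row some children have nonzero output, the leftmost of these outputs becomes the input of $Q$, and the others are removed. If this never happens, the input is $0$.

\item[(iii)] From the arrival of the input until $t_Q$, the field $f_Q$ solves
\begin{equation}\label{dir}
\partial_tf=\tfrac12\partial_x^2f+H_N(u,f)\,\dot W\quad\text{on }I_Q,\qquad f=0\ \text{ on }\partial I_Q,
\end{equation}
with the input as initial value. It is $0$ at all other points and times.

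\item[(iv)] If $\|f_Q(t_Q)\|_1\ge m_k$, then $X_Q=f_Q(t_Q)$. Otherwise $X_Q=0$, and $f_Q(t_Q)$ is removed.
\end{enumerate}

Launched boxes are open. Each input arrives no later than $t_Q-r^2$ and is supported within distance $r$ of $x_Q$. By \eqref{count}, its mass is either $0$ or at least $\mu_k$. By Lemma \ref{l:dir}, each $f_Q$ has constant sign, and the mass that it loses at $\partial I_Q$ is also counted as removed.

Let $e=\sum_Qf_Q\one_{\{t<t_Q\}}$. The summands have disjoint supports, because no child of $Q$ is launched once the input of $Q$ has arrived. Since $H_N(z,0)=0$, Lemma \ref{l:dir} shows that until the end of the root,
\begin{equation}\label{aux}
\partial_te=\tfrac12\partial_x^2e+H_N(u,e)\,\dot W+\Xi-K\qquad\text{on }\T .
\end{equation}
Here $\Xi$ is the sum of the seeds, each placed at its own time, and $K$ is an adapted signed measure that records the removals.

Let $J_Q$ be the total mass of the seeds in $Q$, and let $K_Q$ be the total mass removed by $Q$ and its descendants. Both are counted without signs. By \eqref{count}, $n_k'\mu_{k+1}\le\mu_k/2$. Rule (ii) and induction therefore give $J_Q\le\mu_k$. Adding up the mass balances of Lemma \ref{l:dir} gives
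\begin{equation}\label{bal}
\|X_Q\|_1+K_Q=J_Q+Z_Q,\qquad Z_Q=\one_{\{Q\text{ launched}\}}\iint_Q|H_N(u,e)|\,W(\d t\,\d x).
\end{equation}
In particular, $\E\|X_Q\|_1\le\E J_Q$. We write $P_Q$ for the probability that $Q$ is launched.

\begin{lemma}\label{l:inj}
For every box $Q$ of level $k$, $\ \E J_Q\ge\frac14\pi_k\mu_kP_Q$.
\end{lemma}

\begin{proof}
This is clear for leaves. Assume that it holds at level $k+1$. Suppose that $Q$ is launched and that one of its open children is not. Then either $J_Q>\mu_k/2$, or some child has nonzero output. This has probability at most
\[
\frac{2\,\E J_Q}{\mu_k}+\frac{\E J_Q}{m_{k+1}}\le\frac{3\,\E J_Q}{\mu_k}.
\]
By Lemma \ref{l:open}, every child $Q'$ therefore satisfies $P_{Q'}\ge\pi_kP_Q-3\,\E J_Q/\mu_k$. By \eqref{count},
\[
\frac{n_kn_k'\,\pi_{k+1}\,\mu_{k+1}}{4\mu_k}\ge c\,r^{-3\eta+8\zeta+\eta(1+\eta)/2+\eta(5/2-\eta)}=c\,r^{8\eta^3-\eta^2/2}\ge1.
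\]
Summing the induction hypothesis over the children gives $\E J_Q\ge\pi_k\mu_kP_Q-3\,\E J_Q$.
\end{proof}

\subsection{The removed mass}

The next proposition is where the shape of $\sigma$ is used. It says that nearly all the expected mass in a box is carried by the event that the mass is large.

\begin{proposition}\label{p:conc}
For every box $Q$ of level $k$, $\ \E\big[\|f_Q(t_Q)\|_1\wedge m_k\big]\le Cr^{2\eta}\mu_kP_Q$.
\end{proposition}

\begin{proof}
We omit the index $k$ and set $I=I_Q$ and $A=A_k(1)$. Fix one of the finitely many possible arrival times $t_0$. Let $X$ be the input if it arrives at $t_0$ and is nonnegative, and let $X=0$ otherwise. Nonpositive inputs are treated in the same way. Let $f$ solve \eqref{dir} from $X$, and set $H=H_N(u,f)$ and $M(t)=\|f(t)\|_1$. We will show that
\begin{equation}\label{goal}
\E[M(t_Q)\wedge m]\le Cr^{2\eta}\,\mathfrak m,\qquad\text{where }\ \mathfrak m=\E M(t_0)+\P\{X\ne0,\ R_Q\le t_Q\}.
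\end{equation}
This suffices. Indeed, the sum of $\mathfrak m$ over the arrival times and the two signs is at most $\E J_Q$ plus a negligible multiple of $P_Q$, and so is at most $2\mu P_Q$.
\smallskip

\noindent{\it Step 1: an upper bound on the noise.} By Lemma \ref{l:dir}, the martingale $\widehat M(t)=M(t_0)+\int_{t_0}^t\!\int H\,\d W$ dominates $M$. Set
\[
\overline m=r^{5/2-9\eta}=\delta\tau^{1/2},\qquad\underline m=r^{5/2+\eta}.
\]
On $\{X\ne0\}$, let $R$ be the first time $t\ge t_0$ at which $t\ge R_Q$ or $\widehat M(t)\ge\overline m$. On $\{X=0\}$, let $R=t_0$. By Doob's inequality and optional stopping,
\begin{gather}
\P\{X\ne0,\ R\le t_Q\}\le\mathfrak m/\overline m,\label{doob}\\
\E\int_{t_0}^{R\wedge t_Q}\!\!\int H^2\,\d x\,\d t\le\E[\widehat M(R\wedge t_Q)^2;\ R>t_0]\le\overline m\,\mathfrak m .\label{qv}
\end{gather}

\noindent{\it Step 2: a lower bound on the noise.} Let $G^I$ be the Dirichlet heat kernel on $I$. For $t_0+\tau\le t\le t_Q$, write
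\[
f(t,x)=y(t,x)+\Delta(t,x),\qquad y(t,\cdot)=G^I_\tau f(t-\tau).
\]
Here $\Delta$ is the stochastic convolution of $H$ with $G^I$ over $[t-\tau,t]$. The integrals below are over these $t$ and over $x\in I$.

On $\{R>t-\tau\}$, we have $\int y\,\d x\le\overline m$ and $0\le y\le\overline m\tau^{-1/2}=\delta$. Hence $y\le(f\wedge\delta)+|\Delta|$, and \eqref{slope} gives
\[
S^2\one_A(u)\,y^2\le2H^2+2S^2\one_A(u)\,\Delta^2 .
\]
On $\{t\le R\}$, we may replace $H$ by $H\one_{[t_0,R]}$ in the definition of $\Delta$. By \eqref{par1} and \eqref{sizeA}, $S^2|A|\tau^{1/4}\le C$. Lemma \ref{l:trace} applies because of \eqref{good}. Together with \eqref{qv}, it gives
\begin{equation}\label{before}
\E\iint\one_{\{t\le R\}}\,S^2\one_A(u)\,y^2\le C\,\overline m\,\mathfrak m .
\end{equation}

On $\{t-\tau<R<t\}$, the variable $y(t,x)$ is $\F_R$-measurable. By \eqref{good} and Proposition \ref{p:dens}, $\P\{u(t,x)\in A\mid\F_R\}\le C|A|(t-R)^{-1/4}$ there. Using $\int y^2\,\d x\le\delta\,\overline m$ and \eqref{doob}, we get
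\begin{equation}\label{after}
\E\iint\one_{\{t-\tau<R<t\}}\,S^2\one_A(u)\,y^2\le CS^2|A|\,\tau^{3/4}\,\delta\,\overline m\cdot\frac{\mathfrak m}{\overline m}\le C\,\overline m\,\mathfrak m .
\end{equation}

Finally, on $\{R>t-\tau\}$, \eqref{good} shows that $G_\tau u(t-\tau)(x)$ lies within $\tau^{1/4}$ of the center of one of the intervals that form $A$. The lower bound in Proposition \ref{p:dens} then gives $\P\{u(t,x)\in A\mid\F_{t-\tau}\}\ge c\,\delta\tau^{-1/4}$. Since $y(t,x)$ is $\F_{t-\tau}$-measurable and $S^2\delta=1/\rho$, \eqref{before} and \eqref{after} imply
\begin{equation}\label{ysq}
\E\iint\one_{\{R>t-\tau\}}\,y^2\le C\rho\,\tau^{1/4}\,\overline m\,\mathfrak m .
\end{equation}

\noindent{\it Step 3: conclusion.} Let $\bar M(t)=\int y(t,x)\,\d x=\E[M(t)\mid\F_{t-\tau}]$. Then $\bar M(t)^2\le|I|\int y^2\,\d x$. The range of $t$ in \eqref{ysq} has length at least $r^2/2$. So there is a deterministic $t$ such that
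\[
\E[\one_{\{R>t-\tau\}}\bar M(t)^2]\le C\,r^{-2}\,|I|\,\rho\,\tau^{1/4}\,\overline m\,\mathfrak m=C\,r^{13\eta-\zeta}\,\overline m\,\mathfrak m .
\]
Since $M$ is a supermartingale, Jensen's inequality gives $\E[M(t_Q)\wedge m]\le\E[\bar M(t)\wedge m]$. Moreover,
\[
\bar M(t)\wedge m\le m\,\one_{\{X\ne0,\,R\le t_Q\}}+\underline m\,\one_{\{X\ne0\}}+\one_{\{R>t-\tau\}}\,\bar M(t)^2/\underline m .
\]
We take expectations, using \eqref{doob} and $\P\{X\ne0\}\le\mathfrak m/\mu$. Because $m/\overline m=\underline m/\mu=r^{2\eta}$ and $\overline m/\underline m=r^{-10\eta}$, we obtain \eqref{goal}.
\end{proof}

\begin{lemma}\label{l:loss}
Let $Q_0$ be the root. If $k_0$ is large enough, then $\E K_{Q_0}\le\frac14\E J_{Q_0}$ for all $N>k_0$.
\end{lemma}

\begin{proof}
A box $Q$ of level $k$ removes mass in three ways.

By Proposition \ref{p:conc}, the expected mass removed under rule (iv) is at most $Cr^{2\eta}\mu_kP_Q$.

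The expected mass lost at $\partial I_Q$ is at most $\E J_Q\le\mu_kP_Q$ times the probability that a Brownian motion travels a distance $r^{1-\zeta}/4$ within time $3r^2$. This probability is negligible.

For rule (ii), let $Q'\ne Q''$ be children in the same row. By \eqref{bal}, $0\le\|X_{Q'}\|_1\le\mu_{k+1}+Z_{Q'}$, and the same holds for $Q''$. The stochastic integrals $Z_{Q'}$ and $Z_{Q''}$ are over boxes with disjoint interiors. Given $\F_{s_Q}$, they are centered and orthogonal. Hence
\[
\E\big[\|X_{Q'}\|_1\|X_{Q''}\|_1\big]\le\mu_{k+1}^2P_Q .
\]
An output $X_{Q'}$ is removed only if $\|X_{Q''}\|_1\ge m_{k+1}$ for some such $Q''$. By \eqref{count}, the expected mass removed in this way is at most
\[
n_k(n_k')^2\,\mu_{k+1}^2P_Q/m_{k+1}\le r^{3\eta}\mu_kP_Q .
\]

By Lemma \ref{l:inj}, the sum of the three contributions is at most $Cr_k^\eta\,\E J_Q$. The sum of $J_Q$ over the boxes of any one level is $J_{Q_0}$. Therefore $\E K_{Q_0}\le C\sum_{k\ge k_0}r_k^\eta\,\E J_{Q_0}$.
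\end{proof}

\subsection{Passing to the limit}

Fix $k_0$ as in Lemma \ref{l:loss}. Let $e_N$ solve \eqref{aux} on $[0,T]$ with the same seeds, but with no removals:
\[
e_N=U_N+Y_N,\qquad U_N(t)=\mu_N\sum_{\substack{Q\text{ launched leaf}\\ s_Q\le t}}\epsilon_Q\,G_{t-s_Q}\phi_Q,\qquad Y_N=\cS_0(H_N(u,e_N)).
\]
Until the end of the root, $w=e_N-e$ solves $\partial_tw=\frac12\partial_x^2w+bw\dot W+K$. The coefficient $b=(H_N(u,e_N)-H_N(u,e))/w$ is predictable and bounded. The total variation of $K$ is at most $K_{Q_0}$, which is square integrable by \eqref{bal}. By Lemma \ref{l:L1}, $\E\|w(t)\|_1\le\E K_{Q_0}$ for a.e.\ $t$. This bound does not involve the Lipschitz constant of $\sigma_N$.

For $2r_{k_0}^2\le t<3r_{k_0}^2$, we have $e=f_{Q_0}$, and so $\E\|e(t)\|_1\ge\E\|X_{Q_0}\|_1=\E J_{Q_0}-\E K_{Q_0}$. By Lemmas \ref{l:loss} and \ref{l:inj},
\begin{equation}\label{lower}
\int_0^T\E\|e_N(t)\|_1\,\d t\ge\tfrac12r_{k_0}^2\,\E J_{Q_0}\ge\tfrac18r_{k_0}^2\pi_{k_0}\mu_{k_0}=:c_0>0,
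\end{equation}
and $c_0$ does not depend on $N$.

Whether a leaf is launched depends only on $(u,W)$ and on the signs of leaves that start strictly earlier. The terms of $U_N$ are therefore orthogonal, and
\[
\E\|U_N(t)\|_2^2\le\frac{\mu_N}{r_N}\,\E J_{Q_0}\le r_N^{3/2-\eta}\longrightarrow0 .
\]
Now $u+Y_N=\cS_0\big(\sigma(u)+H_N(u,e_N)\big)$, and
\[
|\sigma(u)+H_N(u,e_N)-\sigma(u+Y_N)|\le2\|\sigma-\sigma_N\|_\infty+2|U_N|^{1/4}.
\]
Thus $u+Y_N-\cS_0(\sigma(u+Y_N))\to0$ in $L^2(\Omega\times[0,T]\times\T)$.

Since $|H_N|\le1$, the H\"older norms of $Y_N$ have bounded moments. Regard $W$ as a Brownian sheet. Then the laws of $(W,u,Y_N)$ are tight in the uniform topology. Let $(W,u,Y)$ be a limit in law along a subsequence. The independence of the increments of $W$ from the past of the triple is preserved in the limit. The stochastic convolutions also converge. Indeed, their integrands are bounded continuous functions of equicontinuous fields, so they are approximated in $L^2$ by Riemann sums, uniformly in $N$. Therefore $u$ and $u'=u+Y$ both solve \eqref{SHE} with the noise $W$. By \eqref{lower} and uniform integrability, $\int_0^T\E\|Y(t)\|_1\,\d t\ge c_0$. \qed

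\section{Technical results}\label{s:tech}

This section contains the three lemmas that were used in Sections \ref{s:uniq} and \ref{s:non}.

\begin{lemma}\label{l:trace}
Let $\tau\le1$. Let $R$ be a stopping time such that $[u(t)]\le\tau^{-1/16}$ for $t_0\le t<R$. Let $k(t,a,x,y)$ be a deterministic kernel that vanishes unless $0<t-a\le\tau$ and satisfies $\int k^2\,\d x\le C_0(t-a)^{-1/2}$. For a predictable field $h$, set $\Delta(t,x)=\int_{t_0}^t\!\int k\,h(a,y)\,W(\d a\,\d y)$. Then for every $\varphi\in L^2(\R)$,
\[
\E\int_{t_0}^{T}\!\!\int\one_{\{t\le R\}}\,\varphi(u(t,x))^2\,\Delta(t,x)^2\,\d x\,\d t\le CC_0\,\tau^{1/4}\,\|\varphi\|_2^2\ \E\int_{t_0}^T\!\!\int h^2\,\d y\,\d a .
\]
\end{lemma}

\begin{proof}
Let $\ep_j=2^{-j}\tau$ for $j\ge0$, and let $\Delta_j$ be the part of $\Delta$ in which $\ep_{j+1}<t-a\le\ep_j$. This part is $\F_{t-\ep_{j+1}}$-measurable, and it vanishes unless $t-\ep_{j+1}>t_0$. Applying Proposition \ref{p:dens} at time $t-\ep_{j+1}$ gives
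\[
\E[\one_{\{t\le R\}}\varphi(u(t,x))^2\Delta_j^2]\le C\ep_j^{-1/4}\|\varphi\|_2^2\,\E[\Delta_j^2].
\]
By the It\^o isometry, $\iint\E[\Delta_j^2]\le CC_0\,\ep_j^{1/2}\,\E\iint h^2$. We conclude by Minkowski's inequality, since $\sum_j\ep_j^{1/8}\le C\tau^{1/8}$.
\end{proof}

\begin{lemma}\label{l:L1}
Let $D$ be $\T$, or an interval with Dirichlet conditions. Let $b$ be bounded and predictable, and let $w_0\in L^2(\Omega\times D)$ be $\F_{t_0}$-measurable. If $D=\T$, let $K$ be an adapted signed measure on $[t_0,T]\times\T$ with square integrable total variation. Otherwise, let $K=0$. Suppose that $w\in L^2(\Omega\times[t_0,T]\times D)$ is a predictable mild solution of
\[
\partial_tw=\tfrac12\partial_x^2w+b\,w\,\dot W+K,\qquad w(t_0)=w_0 .
\]
Then for a.e.\ $t$, $\ \E\|w(t)^\pm\|_1\le\E\|w_0^\pm\|_1+\E K^\pm([t_0,t]\times D)$.
\end{lemma}

\begin{proof}
We first regularize the equation. Project the noise onto the first $n$ eigenfunctions of the Laplacian. Convolve $K$ with a smooth probability density supported in $(0,\ep)\times(-\ep,\ep)$, which preserves adaptedness. Call the resulting solution $w^{n,\ep}$.

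For large $\lambda$, the map that sends $h$ to the stochastic convolution of $bh$ is a strict contraction of $L^2$ with weight $e^{-\lambda t}$. By Bessel's inequality, the same is true with the projected noise, uniformly in $n$, and the projected maps converge strongly. The heat convolution of $K$ is in $L^2$, because the other terms of the mild equation are. Its mollifications therefore converge in $L^2$. Hence $w^{n,\ep}\to w$ in $L^2$, and it suffices to consider the regularized equation.

That equation has a variational solution, and It\^o's formula applies to $\int\psi(w)\,\d x$ when $\psi$ is $C^2$ with $\psi'(0)=0$ and $\psi''$ bounded (see \cite{Krylov}). Take $\psi$ convex and zero on $(-\infty,0]$, with $\psi'=1$ on $[\kappa,\infty)$ and $\psi''\le2/\kappa$. The Laplacian contributes $-\frac12\int\psi''(w)|\partial_xw|^2\le0$. The It\^o correction is at most $C_n\kappa$, since $\psi''(w)w^2\le2\kappa$. The forcing contributes at most the integral of its positive part. Take expectations and let $\kappa\downarrow0$. For the negative part, replace $w$ by $-w$.
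\end{proof}

\begin{lemma}\label{l:dir}
Let $f$ solve \eqref{dir} on an interval $I$, from a continuous square integrable initial value $f(t_0)\ge0$ that vanishes on $\partial I$. Then $f\ge0$. There is an adapted nonnegative measure $K$ on $[t_0,T]\times\partial I$ such that $f$, extended by zero, solves $\partial_tf=\frac12\partial_x^2f+H_N(u,f)\dot W-K$ on $\T$. In particular,
\[
\|f(t)\|_1+K([t_0,t]\times\partial I)=\|f(t_0)\|_1+\int_{t_0}^t\!\int_IH_N(u,f)\,W(\d a\,\d x).
\]
The same holds, with the signs reversed, if $f(t_0)\le0$.
\end{lemma}

\begin{proof}
Since $H_N$ is Lipschitz in $f$, there is a unique continuous solution \cite{Walsh}. It is nonnegative by Lemma \ref{l:L1}, applied with $b=H_N(u,f)/f$. Say $I=[0,\ell]$. For $\phi\in C^2(I)$, set
\[
\mathcal A_t(\phi)=\langle f(t_0)-f(t),\phi\rangle+\frac12\int_{t_0}^t\langle f(a),\phi''\rangle\,\d a+\int_{t_0}^t\!\int_I\phi\,H_N(u,f)\,W(\d a\,\d x).
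\]
The weak form of \eqref{dir} says that $\mathcal A(\phi)=0$ when $\phi(0)=\phi(\ell)=0$. By linearity, $\mathcal A_t(\phi)=\phi(0)\mathcal A^0_t+\phi(\ell)\mathcal A^\ell_t$ for two continuous adapted processes $\mathcal A^0$ and $\mathcal A^\ell$.

Take $\phi=((1-x/\ep)^+)^3$ with $\ep<\ell$. In any increment of $\mathcal A^0=\mathcal A(\phi)$, the middle term is nonnegative, and the other two terms tend to $0$ in probability as $\ep\downarrow0$. So $\mathcal A^0$ is nondecreasing, and the same argument applies to $\mathcal A^\ell$.

Let $K$ be the measure with these two distribution functions at the two endpoints. Then $f$ satisfies the weak form of the stated equation on $\T$. The mild form follows by testing against Fourier modes, and the mass balance follows by taking $\phi=1$.
\end{proof}

\end{document}
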